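\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\fF}{\mathfrak F}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Div}{div}

\title{The Least Entropy in an Isotopy Class of Closed Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a closed hypersurface in $\R^{n+1}$ whose entropy does not exceed that of $\Sp^k\times\R^{n-k}$ can be reduced to the empty set by isotopies and compressions along discs of dimension at least $k+2$. This holds for all $n\ge3$ and $1\le k\le n-1$. Together with a converse, it determines the infimum of the entropy over every isotopy class.
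\end{abstract}
\maketitle

\section{Introduction}

For a smooth, properly embedded hypersurface $\Sigma\subset\R^{n+1}$, the \emph{Gaussian surface area} and the \emph{entropy} of Colding--Minicozzi \cite{CM} are
\[
F[\Sigma]=(4\pi)^{-\frac n2}\int_\Sigma e^{-\frac{|x|^2}4}\,d\mathcal H^n,\qquad
\lambda[\Sigma]=\sup_{y\in\R^{n+1},\ \rho>0}F[\rho\Sigma+y].
\]
Write $\lambda_k=\lambda[\Sp^k]=\lambda[\Sp^k\times\R^l]$. By Stone \cite{Stone},
\[
\lambda_k=|\Sp^k|\Big(\frac{k}{2\pi e}\Big)^{k/2},\qquad 2>\lambda_1>\lambda_2>\cdots>\sqrt2 .
\]
Every closed hypersurface has entropy at least $\lambda_n$, with equality only for round spheres \cite{BW1,Zhu}.

Bernstein--Wang \cite{BW2} proved that a closed hypersurface in $\R^4$ of entropy at most $\lambda_2$ is diffeomorphic to $\Sp^3$. It is even isotopic to the round sphere \cite{BW3,CCMS}, and the threshold $\lambda_1$ in $\R^4$ is treated in \cite{DH}. Chodosh--Mantoulidis--Schulze \cite{CMS} showed that if $n\le5$, then generic mean curvature flows of entropy below $\lambda_1$ have only cylindrical singularities. The topological change in such flows is described by Bamler--Schulze--Wang \cite{BSW}. For $n\ge6$ the corresponding results of \cite{BW2,CCMS,CMS} are conditional on hypotheses about minimal cones and self-shrinkers. Some of these hypotheses fail below $\lambda_1$: the Simons cone has entropy $15\pi/32<\lambda_1$. For closed self-shrinkers, sharp bounds in terms of homology were found by Hershkovits--White \cite{HeW}.

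In this article we settle the problem in every dimension and at every threshold. Let $D\subset\R^{n+1}$ be an embedded $i$-disc, $0\le i\le n+1$, which meets $\Sigma$ transversally and exactly in $\partial D$. Thicken it to $D\times B^{n+1-i}$. The \emph{compression} of $\Sigma$ along $D$ replaces $\partial D\times B^{n+1-i}$ by $D\times\Sp^{n-i}$. The disc may lie on either side of $\Sigma$, and for $i=n+1$ a spherical component is deleted. We call $\Sigma$ \emph{$k$-compressible} if finitely many isotopies and compressions along discs of dimension at least $k+1$ take it to the empty set.

\begin{thm}\label{Main}
Let $n\ge3$ and $1\le k\le n-1$. If $\Sigma\subset\R^{n+1}$ is a closed connected hypersurface with $\lambda[\Sigma]\le\lambda_k$, then $\Sigma$ is $(k+1)$-compressible.
\end{thm}

Nothing more can be said about the isotopy class. Let $d(\Sigma)\le n$ be the largest $k$ for which $\Sigma$ is $k$-compressible.

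\begin{thm}\label{Inf}
For every closed connected hypersurface $\Sigma\subset\R^{n+1}$, $n\ge3$, one has $d(\Sigma)\ge1$ and
\[
\inf\{\lambda[\Sigma']:\Sigma'\text{ is isotopic to }\Sigma\}=\lambda_{d(\Sigma)}.
\]
The infimum is attained only if $d(\Sigma)=n$.
\end{thm}

\begin{cor}\label{Cor}
Under the hypotheses of Theorem \ref{Main}, $\Sigma$ is diffeomorphic to the boundary of a compact parallelizable manifold built from handles of index at most $n-k-1$, and it admits a metric of positive scalar curvature. If $k=n-1$, then $\Sigma$ is isotopic to the round sphere.
\end{cor}

The theorem of \cite{BW2} is contained in the case $n=3$, $k=2$. For $n\le5$, Theorem \ref{Main} also follows by combining \cite{CMS} and \cite{BSW}.

The proof of Theorem \ref{Main} has two parts. When $2k+3\le n$, we make no attempt to avoid non-cylindrical singularities. We show that, in the regularized level set flow of Evans--Spruck \cite{ES}, every critical point either has the index of an admissible neck or has an almost stationary critical value. The mechanism is the fast growth of positive Jacobi fields exploited in \cite{CCMS,CMS}, and reading off the index from a convex blow-up is as in \cite{BSW}. Slow critical points can then be outrun by a rearrangement in the manner of Cerf \cite{Cerf}. This argument is unaffected by minimal cones.

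When $2k+3>n$, there are no non-flat minimal cones of entropy below $\lambda_k$, but non-cylindrical self-shrinkers may still have large spines. We remove them by a forcing term, chosen with the local lemma of Erd\H os--Lov\'asz \cite{EL}. Modifying the flow at later times goes back to \cite{CM} (see also \cite{Sz}), and induction on density is the strategy of \cite{CCMS}.

\begin{rem}
Two recent preprints are used. Both parts rely on the work of Bamler--Lai \cite{BL}. The range $2k+3>n$ also relies on the proof of the Solomon--Yau conjecture in \cite{SY}. We do not prove generic regularity of the flow, nor do we decide whether the unperturbed flow of every closed hypersurface of entropy at most $\lambda_{n-1}$ shrinks smoothly to a round point.
\end{rem}

Section \ref{Back} collects notation and background. Sections \ref{Crit} and \ref{Rearr} treat the range $2k+3\le n$, and Sections \ref{Shr} and \ref{Force} treat the range $2k+3>n$. In Section \ref{Surg} we estimate the entropy of a surgery and prove the results above.

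\section{Notation and Background}\label{Back}

Until Section \ref{Surg} we fix $n\ge3$, $1\le k\le n-1$, a closed hypersurface $\Sigma$ and a number $\Lambda$ with
\[
\lambda[\Sigma]<\Lambda<\lambda_k .
\]

\subsection{Flows and Gaussian densities}
Let $W$ be a smooth time-dependent vector field. A \emph{flow driven by $W$} is a unit-regular, cyclic, integral Brakke flow $\{\mu_t\}$ with velocity $\mathbf H+W^\perp$, where $\mathbf H=-H\nu$. We use the compactness and local regularity theorems for such flows freely \cite{Ilm,Wh1,Wh2}. For $X=(x_0,t_0)$ and $t<t'\le t_0$ put
\begin{gather*}
\Phi_X=(4\pi(t_0-t))^{-\frac n2}e^{-\frac{|x-x_0|^2}{4(t_0-t)}},\qquad
\psi_X=(t_0-t)H-\tfrac12(x-x_0)\cdot\nu,\\
\Theta_X(t)=\int\Phi_X\,d\mu_t,\qquad
D_X(t,t')=\int_t^{t'}\!\!\int\frac{\psi_X^2}{(t_0-s)^2}\,\Phi_X\,d\mu_s\,ds .
\end{gather*}
Note that $\psi_X$ is an affine function of $X$. Huisken's monotonicity formula gives
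\begin{equation}\label{Mono}
\Theta_X(t')+\tfrac12D_X(t,t')\le\Theta_X(t)+\tfrac12\int_t^{t'}\!\!\int|W|^2\Phi_X\,d\mu_s\,ds .
\end{equation}
The Gaussian density is $\Theta(X)=\lim_{t\to t_0}\Theta_X(t)$. The flow \emph{viewed from $X$ at scale $\rho$} is obtained by moving $X$ to the origin and dilating parabolically by $\rho^{-1}$.

\subsection{Self-shrinkers}
A \emph{shrinker} is a non-zero cyclic integral $F$-stationary varifold of codimension one and entropy less than $2$. The \emph{cylinders} are the rotations of $\Sp^j(\sqrt{2j})\times\R^l$ with $j\ge1$, $l\ge0$. The regular part of a shrinker is connected, and its singular set has codimension at least three. If the singular set is non-empty, then some iterated tangent cone is the product of a Euclidean space and a non-flat minimal cone with smooth link \cite[Section 2]{CMS}. On $\reg S$, let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to the measure $e^{-|x|^2/4}\mathcal H^{\dim S}$, and let
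\[
L=\Delta-\tfrac12x\cdot\nabla+|A|^2+\tfrac12 .
\]
Then $LH=H$ and $L(v\cdot\nu)=\frac12v\cdot\nu$ for constant vectors $v$ \cite{CM}. The following is essentially in \cite{CM,Zhu}.

\begin{lem}\label{Eig}
If a shrinker $S$ of dimension $m\ge4$ is neither a hyperplane nor a cylinder, then $\langle Lf,f\rangle>\|f\|^2$ for some $f\in C_c^\infty(\reg S)$. For smooth $S$ this holds in every dimension.
\end{lem}
\begin{proof}
Otherwise there is a positive solution of $Lw=w$ on $\reg S$, and $\|\chi w\nabla(H/w)\|\le2\|H\nabla\chi\|$ for all cutoff functions $\chi$. Since $|H|\le|x|/2$ and the singular set has zero capacity, $H/w$ is constant. A shrinker with $H\ge0$ is a cylinder or a cone \cite{Zhu}, so $S$ is a non-flat cone. By \cite{Zhu}, for each $\eps>0$ there is a function $g$, compactly supported in the regular part of the link, with $\int g^2=1$ and $\int(|A|^2g^2-|\nabla g|^2)\ge m-1-\eps$. For $f=\chi(r)g/r$ one computes
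\[
\langle Lf,f\rangle-\|f\|^2\ge\int_0^\infty\big((2-\eps)r^{-4}\chi^2-r^{-2}(\chi')^2\big)r^{m-1}e^{-r^2/4}\,dr .
\]
As $m\ge4$, this is positive when $\chi$ cuts off close enough to $0$ and $\infty$.
\end{proof}

\subsection{Cylindrical singularities}
An ancient flow is \emph{asymptotically cylindrical} if a tangent flow at $-\infty$ is a multiplicity-one shrinking cylinder. All of them are then the same \cite{CIM,BL}.

\begin{thm}[{\cite[Theorems 1.2, 1.10, 1.15]{BL}}]\label{BLThm}
Consider unit-regular integral Brakke flows without forcing.
\begin{enumerate}
\item An asymptotically cylindrical flow is smooth and convex until it becomes extinct.
\item Suppose $\cM_i\to\cM$, that $X$ is a cylindrical singularity of $\cM$, and that $X_i\in\spt\cM_i$ tend to $X$. For large $i$, either $X_i$ is a cylindrical singularity, or it is a regular point with $H\ne0$. In the second case, the flows viewed from $X_i$ at scale $|H|^{-1}$ subconverge smoothly, for $t\le0$, to an asymptotically cylindrical flow.
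\end{enumerate}
\end{thm}

Item (2) is deduced from the classification behind (1) by blowing up, so it only requires the forcing to vanish near $X$.

\begin{lem}\label{Rank}
Let $G$ be a smooth time slice of an asymptotically cylindrical flow in $\R^{n+2}$ of entropy less than $\lambda_k$. Suppose that $\nu\cdot\e\ge0$ on $G$ and $\nu(p)=\e$. Then $A(p)$ is semi-definite of rank at least $k+2$.
\end{lem}
\begin{proof}
By convexity and the strong maximum principle, the flow is the product of a Euclidean space and a strictly convex flow of some dimension $q$. The asymptotic cylinder has a factor $\Sp^j$ with $k+1\le j\le q$. If $q=j$, then the strictly convex factor is closed, so $-\e$ also occurs as a normal. Hence $q\ge k+2$.
\end{proof}

\subsection{The regularized level set flow}\label{Reg}
Choose $s_0>0$ small and a smooth function $u_0$ on $\R^{n+1}$ which is a negative constant near infinity. We require that, on $\{|u_0|\le3s_0\}$, it is the signed distance to $\Sigma$, positive inside, and that its level sets there have entropy less than $\Lambda$. For a compactly supported $W$, let $u=u^\eps$ be the smooth solution, for all $t\ge0$, of
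\begin{equation}\label{LSF}
\partial_tu=\Delta u-\frac{D^2u(\nabla u,\nabla u)}{\eps^2+|\nabla u|^2}-W\cdot\nabla u,\qquad u(\cdot,0)=u_0;
\end{equation}
see \cite{ES}. The graphs $G^\eps_t\subset\R^{n+2}$ of $u^\eps/\eps$ form a smooth flow driven by $(W,0)$. Let $\e$ be the vertical unit vector and $h=\nu\cdot\e>0$.

As $\eps\to0$, vertical translates of $G_0^\eps$ converge smoothly to the products $\{u_0=s\}\times\R$. By \eqref{Mono} and local regularity, there is a $T$ such that the following hold for small $\eps$. The set $\{u^\eps\ge-s_0,\ t\le T\}$ lies in a fixed compact set and does not meet $\{t=T\}$. For a fixed short time, $u^\eps(\cdot,t)$ has no critical value in $[-s_0,s_0]$. If $W=0$, then every blow-up limit at points with $|u^\eps|\le s_0$ has entropy at most $\Lambda$.

A flow $\cM$ from $\Sigma$ driven by $W$ is \emph{approximable} if $\cM\times\R$ is the limit of $G^{\eps_i}-(c_i/\eps_i)\e$ for some $\eps_i,c_i\to0$.

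\begin{lem}\label{Approx}
Approximable flows exist. If $W'=W$ for $t\le s$, then every approximable flow for $W$ agrees up to time $s$ with one for $W'$.
\end{lem}
\begin{proof}
For each ball $B$, the integral of $h$ over $G_t^\eps\cap(B\times\R)$ is $|B|$. So, in any limit of vertical translates, $|\nu\cdot\e|$ is integrable over $B\times\R\times[0,T]$. Translate such a limit vertically to infinity. The resulting flow has $\nu\cdot\e=0$ almost everywhere, hence is a product (cf.\ \cite[Section 8]{Ilm}). It is approximable by a diagonal argument. For the second claim, begin with the given $\eps_i$ and $c_i$. The translation does not affect the part of the limit that is already a product.
\end{proof}

\subsection{Compressions}
Compression along an $i$-disc is undone by compression along a transverse $(n+1-i)$-disc. Call a critical point of $u(\cdot,t)$ \emph{good} if $\partial_tu\ne0$ there and $D^2u$ has at least $k+2$ eigenvalues with the same sign as $\partial_tu$. This is an open condition.

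\begin{lem}\label{Good}
Suppose that $\{u=c\}\subset\R^{n+1}\times[0,T)$ is compact, and that all critical points of the functions $u(\cdot,t)$ on it are good and have $t>0$. Then $\{u(\cdot,0)=c\}$ is $(k+1)$-compressible.
\end{lem}
\begin{proof}
The set $\{u=c\}$ is a smooth hypersurface. At a critical point of $t$ on it, the Hessian of $t$ is $-D^2u/\partial_tu$. After a small perturbation, $t$ is a Morse function with all indices at least $k+2$. Passing a critical point of index $i$ compresses the time slice along an $i$-disc.
\end{proof}

\section{Critical Points of the Regularized Flow}\label{Crit}

In this section $W=0$. We begin with a Liouville theorem.

\begin{prop}\label{Liou}
Let $\{G_t\}_{t\le0}$ be a smooth, connected, properly embedded mean curvature flow in $\R^{n+2}$ with entropy at most $\Lambda$. If $h=\nu\cdot\e$ is positive and $|A|\le Ch$, then the flow is a static hyperplane or is asymptotically cylindrical.
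\end{prop}
\begin{proof}
Suppose not. Then every limit of the rescaled flow $e^{\tau/2}G_{-e^{-\tau}}$ as $\tau\to-\infty$ is a shrinker to which Lemma \ref{Eig} applies, and the convergence is smooth on its regular part. By compactness there is a $\delta>0$ with the following property. For each sufficiently negative integer $j$, the rescaled flow has a point $p_j\in B_{1/\delta}$ at time $j$ where $|A|\ge\delta$ and the regularity scale is at least $\delta$. Let $h_j$ be the value of $h$ at $p_j$. Undoing the rescaling gives
\begin{equation}\label{hj}
C^{-1}\delta e^{j/2}\le h_j\le1 .
\end{equation}

We claim that, for some integer $l\ge1$,
\begin{equation}\label{Grow}
h_j\ge e^{l/2+1}h_{j-l}\quad\text{for all sufficiently negative }j .
\end{equation}
If not, then for each $l$ the inequality fails at some $j=j(l)$, which we may take as negative as we like. Along a subsequence, the rescaled flows on $[j-l,j]$ then converge, uniformly in time, to a single shrinker $S$. The points $p_j$ and $p_{j-l}$ converge to points of $\reg S$.

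Take $f\in C_c^\infty(\reg S)$ with $\|f\|=1$ and $\langle Lf,f\rangle=1+2c>1$. Along the rescaled flow $h$ satisfies $\partial_\tau h=(L-\frac12)h$. We view this as an equation on compact subsets of $\reg S$, whose coefficients converge to those of $S$. Integrating by parts and completing the square gives, for large $l$,
\[
\frac{d}{d\tau}\langle f^2,\log h\rangle\ge\langle Lf,f\rangle-\tfrac12-o(1)\ge\tfrac12+c .
\]
Since $\reg S$ is connected, the parabolic Harnack inequality gives $h\ge h_{j-l}/C_S$ on $\spt f$ at time $j-l+1$, and $h\le C_Sh_j$ on $\spt f$ at time $j-1$. Thus $h_j\ge C_S^{-2}e^{(1/2+c)(l-2)}h_{j-l}$. For large $l$ this contradicts the choice of $j$, which proves \eqref{Grow}.

Iterating \eqref{Grow} gives $h_{j-ml}\le e^{-ml/2-m}$. This contradicts \eqref{hj} as $m\to\infty$.
\end{proof}

\begin{prop}\label{Slow}
Given $\beta>0$, the following holds for all small $\eps$. Every critical point of $u^\eps(\cdot,t)$ with $|u^\eps|\le s_0$ and $t\le T$ is good or satisfies $|\partial_tu^\eps|<\beta$.
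\end{prop}
\begin{proof}
On $G_0^\eps$ one has $|A|\le Ch/\eps$, where $C$ depends only on $u_0$. As in \cite{EH},
\[
(\partial_t-\Delta)\frac{|A|^2}{h^2}\le2\nabla\log h\cdot\nabla\frac{|A|^2}{h^2},
\]
so this bound persists.

Suppose the conclusion fails at points $(x_i,t_i)$, with $\eps_i\to0$. The $t_i$ are bounded away from zero. View the graphs from the corresponding points at scale $\eps_i$. The rescaled flows satisfy $|A|\le Ch\le C$, and $h=1$ at the origin. Their second fundamental form there is, up to sign, $D^2u^{\eps_i}(x_i,t_i)$, whose trace is $\partial_tu^{\eps_i}(x_i,t_i)$ by \eqref{LSF}.

A subsequence converges smoothly. The component of the limit through the origin has $h>0$ by the strong maximum principle, and it is not flat because $|\partial_tu^{\eps_i}|\ge\beta$. By Proposition \ref{Liou} and Lemma \ref{Rank}, the limit of $D^2u^{\eps_i}(x_i,t_i)$ is semi-definite of rank at least $k+2$. So $(x_i,t_i)$ is good for large $i$, a contradiction.
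\end{proof}

\section{A Rearrangement Procedure}\label{Rearr}

\begin{thm}\label{SmallK}
If $2k+3\le n$, then $\Sigma$ is $(k+1)$-compressible.
\end{thm}
\begin{proof}
Let $\beta=s_0/(4T)$, and let $v_t=u^\eps(\cdot,t)$ be given by Proposition \ref{Slow}. Modify it where $v_t<-s_0$ so that it extends to $\Sp^{n+1}=\R^{n+1}\cup\{\infty\}$, with a non-degenerate minimum at $\infty$. The conclusion of Proposition \ref{Slow} is open, so we may make $v_t$ and a family of metrics generic \cite{Cerf,HaW}. Then all critical points are non-degenerate, apart from finitely many births and deaths, which occur at distinct times. Assign the index $i+\frac12$ to the degenerate point at which a pair of indices $(i,i+1)$ is born or dies. By transversality, at no time does an upward gradient line run from a critical point to one of smaller index.

Call a set $U$ of critical points of $v_t$, with $\infty\notin U$, \emph{upper} if every upward gradient line that starts in $U$ ends in $U$. A \emph{section} for $U$ is the boundary of a compact smooth domain in $\R^{n+1}$ such that the gradient points strictly inward along the boundary, and the critical points in the domain are those of $U$. We use three elementary facts (cf.\ \cite[Sections 3, 4]{Mil}).
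\begin{enumerate}
\item Every upper set has a section, obtained by rearranging critical values. Any two are isotopic, since both cross exactly once each gradient line that runs from outside $U$ into $U$, and meet no other.
\item A section at time $t$ is still a section at all nearby times.
\item Suppose $U$ and $U\setminus\{p\}$ are upper and $p$ is non-degenerate of index $i$. Then deleting $p$ compresses the section along an $i$-disc, and restoring $p$ compresses it along an $(n+1-i)$-disc.
\end{enumerate}

Set $c_\pm(t)=\pm(s_0/2-\beta t)$, so that $-s_0<c_-<c_+<s_0$. Define
\[
U_t=\{p:\operatorname{ind}p<k+2,\ v_t(p)>c_+(t)\}\cup\{p:\operatorname{ind}p\ge k+2,\ v_t(p)>c_-(t)\}.
\]
Neither the value nor the index decreases along upward gradient lines, so $U_t$ is upper. Also $\Sigma$ is a section for $U_0$, and $U_T=\emptyset$. By genericity, (1) and (2), the isotopy class of the section can change only at finitely many events, of three kinds.

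First, a point of index $i\le k+1$ may cross $c_+$. It has fewer than $k+2$ negative eigenvalues, so $\partial_tv>-\beta=c_+'$ there. Hence it enters $U_t$, and the section is compressed along a disc of dimension $n+1-i\ge n-k\ge k+2$.

Second, a point of index $i\ge k+2$ may cross $c_-$. If it leaves $U_t$, the disc has dimension $i\ge k+2$. If it enters, then $\partial_tv\ge c_-'=\beta$. So the point is good with $\partial_tv>0$, and the disc has dimension $n+1-i\ge k+2$.

Third, a pair of indices $(k+1,k+2)$ may be born or die at a level between $c_-$ and $c_+$. At that moment the degenerate point is not in $U_t$. By (2), the section for that moment is a section for $U_t\setminus\{p\}$ at the nearby times when the pair exists, where $p$ is its member of index $k+2$. A death therefore deletes $p$, which is a compression along a $(k+2)$-disc. A birth adds $p$, which is a compression along a disc of dimension $n-k-1\ge k+2$.

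Thus $\Sigma$ is reduced to the empty set by discs of dimension at least $k+2$.
\end{proof}

\section{Self-Shrinkers of Small Entropy}\label{Shr}

In this section and the next we assume that $2k+3>n$, that is, $k\ge\lfloor(n-1)/2\rfloor$. We use the following theorem, whose case $m=2$ is due to Marques--Neves \cite{MN}.

\begin{thm}[\cite{SY}]\label{SYThm}
For $m\ge2$, a closed connected minimal hypersurface of $\Sp^{m+1}$ that is not totally geodesic has volume at least that of the smallest Clifford hypersurface $\Sp^p(\sqrt{p/m})\times\Sp^q(\sqrt{q/m})$, where $p+q=m$.
\end{thm}

Let $\cS$ be the set of shrinkers in $\R^{n+1}$ of entropy at most $\Lambda$ that are neither hyperplanes nor cylinders.

\begin{lem}\label{Smooth}
Every $S\in\cS$ is smooth, and $\cS$ is compact in $C^\infty_{loc}$. Moreover, $L$ is essentially self-adjoint on $C_c^\infty(S)$.
\end{lem}
\begin{proof}
The cone over a Clifford hypersurface has entropy $\lambda_p\lambda_q/\lambda_{p+q}$. If $p\le q$ and $p+q\le n-1$, this exceeds $\lambda_p\ge\lambda_k$. By Theorem \ref{SYThm} and dimension reduction, all shrinkers in $\R^{n+1}$ of entropy at most $\Lambda$ are smooth. Compactness follows from Allard's theorem, because hyperplanes and cylinders are isolated \cite{CIM}.

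Next, $|A|\le C(1+|x|)$ on $S$. Otherwise, point selection would produce a complete non-flat minimal hypersurface of entropy at most $\Lambda$, and its tangent cone at infinity would be a singular shrinker. Suppose that $Lw=\pm iw$ with $\|w\|<\infty$. Let $\chi_R$ be the usual cutoff between radii $R$ and $2R$. Testing the equation with $\chi_R^2\bar w/(1+|x|^2)$ shows that $\|\nabla w/(1+|x|)\|<\infty$. Testing with $\chi_R^2\bar w$ and taking imaginary parts gives $\|\chi_Rw\|^2\le2\langle|\nabla\chi_R||w|,|\nabla w|\rangle\to0$. Hence $w=0$.
\end{proof}

Give the domain $\mathcal D$ of the closure of $L$ its graph norm. For $S\in\cS$, let $Y=\{y:y\cdot\nu\equiv0\}$, so that $S=S'\times Y$. The function $H$ does not vanish identically, and $H$ and $v\cdot\nu$ have different eigenvalues. So, by analyticity,
\begin{equation}\label{Indep}
tH+v\cdot\nu=0\text{ on an open subset of }S\quad\Longrightarrow\quad t=0\text{ and }v\in Y .
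\end{equation}
Let $\Pi$ be the orthogonal projection onto the functions that are affine along $Y$. It commutes with $L$. Put $P=\mathbf 1_{(0,\infty)}(L)\,\Pi$.

\begin{lem}\label{Index}
There are $a>0$ and a finite-dimensional Euclidean space $V$ of smooth compactly supported vector fields on $\R^{n+1}$ with the following property. For each $S\in\cS$ there is a subspace $V_S\subset V$ of dimension $n+3$ such that
\[
\langle Z\cdot\nu,LP(Z\cdot\nu)\rangle\ge a|Z|^2\quad\text{for all }Z\in V_S .
\]
\end{lem}
\begin{proof}
Consider the functions $H$, $v\cdot\nu$ for $v\perp Y$, and $(y\cdot x)H$ for $y\in Y$. They span a space of dimension $n+2$, and their eigenvalues are $1$ or $\frac12$. By Lemma \ref{Eig}, applied to $S'$, the spectral subspace of $(1,\infty)$ contains a non-zero element of $\mathcal D$ that is constant along $Y$. Together these give a subspace of $\mathcal D$ of dimension $n+3$, fixed by $\Pi$, on which $\langle Lf,f\rangle\ge\frac12\|f\|^2$.

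Approximate this subspace in $\mathcal D$ by compactly supported functions, and write these as $f=Z\cdot\nu$. Then $\langle Lf,\Pi'f\rangle\ge\frac14\|f\|^2$ for the projection $\Pi'$ associated with any subspace of $Y$. If $S_i\to S$, then the spaces $Y_i$ subconverge to a subspace of $Y$. So the same vector fields give $\langle Lf,\Pi f\rangle\ge\frac18\|f\|^2$ on all shrinkers near $S$. Finally, $\langle Lf,Pf\rangle\ge\langle Lf,\Pi f\rangle$, and we cover $\cS$ by finitely many such neighborhoods.
\end{proof}

After enlarging $V$, compactness also gives uniformly bounded fields $Z_S\in V$ and constants $R_0,c>0$ such that every element of $V$ is supported in $B_{R_0}$ and, for all $S\in\cS$,
\begin{gather}
\int_S\Div_S(Z_S+b)\le-2\qquad(b\in V,\ |b|\le1),\label{AreaDown}\\
\int_{S\cap B_{R_0/2}}(H+v\cdot\nu)^2\ge c\qquad(|v|\le1).\label{HBelow}
\end{gather}

\section{Removing Non-Cylindrical Singularities}\label{Force}

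A flow is \emph{$\delta$-close to $S$ on $I$} if, in $B_{1/\delta}\times I$, it is smooth and within $\delta$ of $\{\sqrt{-t}\,S\}$ in $C^{\lfloor1/\delta\rfloor}$.

\subsection{Pulses}
Fix small $\sigma,\tau_0>0$, and a smooth function $\zeta\ge0$ supported in $(0,\tau_0)$ with integral one. A \emph{site} with \emph{starting time} $s$ is a point $X_i=(x_i,t_i)$ with $t_i>s$, together with a shrinker $S_i\in\cS$. Its \emph{scale} is $r_i=\sqrt{t_i-s}$. Its \emph{pulse}, with amplitude $\kappa>0$ and parameter $b_i\in V$, $|b_i|\le1$, is the vector field
\[
W_i(x,t)=\frac{\kappa}{r_i}\,\zeta\Big(\frac{t-s}{r_i^2}\Big)\,(Z_{S_i}+b_i)\Big(\frac{x-x_i}{r_i}\Big).
\]

Consider finitely many sites with a common starting time $s$, such that $r^2\le r_i^2\le2r^2$ and $|x_i-x_j|\ge\sigma r$ for $i\ne j$. Given $A_*$ and $\delta_1$, call a point $X=(x_0,t_0)$ with $r^2\le t_0-s\le2r^2$ \emph{quiet} if the following hold. Viewed from $X$ at scale $\sqrt{t_0-s}$, the flow is $\delta_1$-close on $[-1,-\delta_1]$ to an element of $\cS$. In the region $B_{1/\delta_1}\times[-1,-\delta_1]$ it is driven by $\sum W_i$. This region contributes at most $A_*\kappa^2$ to $D_X$.

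\begin{lem}\label{Kick}
Let $\sigma,\tau_0$ be small, depending only on $n$ and $\Lambda$. For every $A_*$ there is a $\delta_1>0$ with the following property. Suppose that $\kappa\le\delta_1$, and that the time-$s$ slice $M$, viewed from each $X_i$ at scale $r_i$, is $\delta_1$-close to $S_i$. Then the $b_i$ can be chosen so that no flow continuing $M$ has a quiet point with $|x_0-x_i|\le\sigma r$ for some $i$.
\end{lem}
\begin{proof}
Choose the $b_j$ independently and uniformly from the unit ball of $V$, and fix a large $R_1$. A choice of those $b_j$ with $|x_j-x_i|\le R_1r$ is \emph{bad for $i$} if, for some choice of the remaining parameters, some flow has a quiet point with $|x_0-x_i|\le\sigma r$.

We claim that, for $\delta_1$ small depending on $R_1$, the bad choices lie in an event of probability at most $C\eps_1$, where $\eps_1=e^{-cR_1^2}$ and $C,c$ are independent of $R_1$. Each such event shares variables with at most $CR_1^{n+1}$ others. So, for large $R_1$, the local lemma \cite{EL} gives a choice that is bad for no $i$.

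Normalize $X_i=(0,0)$ and $r_i=1$, and suppose the claim fails along a sequence with $\delta_1,\kappa\to0$. We may assume that $M$ converges to some $S\in\cS$, and that the sites within distance $R_1r$ converge. Take an orthonormal basis $Z_l$ of $V_S$, and let $\xi$ be the vector of the $n+3$ functions $\xi_l=P(Z_l\cdot\nu)$. Their norms in $\mathcal D$ are uniformly bounded.

\emph{Step 1: the linearized flow.} Take any sequence of bad choices, with quiet points $X$. Any limit of the $X$ has $\psi_X=0$ on $S$. By \eqref{Indep}, it is $(y,0)$ with $y\in Y$ and $|y|\le\sigma$. Pass to the rescaled flow about $X$, with $\tau=0$ at time $s$. A direct computation shows that $\phi=\psi_X/\sqrt{t_0-t}$ and $\omega=\sqrt{t_0-t}\,W\cdot\nu$ satisfy
\[
\partial_\tau\phi=L(\phi-\omega).
\]
Divide by $\kappa$ and take weak limits, keeping the names. We obtain a weak solution on $S\times[0,\infty)$ with $\int_0^\infty\|\phi\|^2\,d\tau\le CA_*$. Here $\omega$ is bounded and vanishes for $\tau\ge3\tau_0$.

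The weak formulation shows that the initial values converge to a distribution $g$, and that $|g(f)|\le C\|f\|_{\mathcal D}$. By Lemma \ref{Smooth}, test functions with values in $\mathcal D$ are allowed. Use $e^{-\tau L}\xi$, which is bounded because $\xi$ has positive spectrum, cut off slowly at large $\tau$. This gives
\begin{equation}\label{Constraint}
g(\xi)=\int_0^\infty\langle\omega,Le^{-\tau L}\xi\rangle\,d\tau .
\end{equation}

Sites farther than $R_1r$ contribute at most $C\eps_1$ to the right side, because of the Gaussian weight. The others contribute a vector $\Psi_y(b)\in\R^{n+3}$ which is affine in $b$ and uniformly Lipschitz in $y$. The part of $\omega$ that is linear in $b_i$ is $e^{-\tau/2}\zeta(1-e^{-\tau})\,b_i(y+e^{-\tau/2}x)\cdot\nu$. So the derivative of $\Psi_y$ in the directions $b_i\in V_S$ is the matrix
\[
\langle Z_m\cdot\nu,L\xi_l\rangle+O(\sigma+\tau_0).
\]
By Lemma \ref{Index}, it has a uniformly bounded inverse once $\sigma$ and $\tau_0$ are small.

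\emph{Step 2: the initial values.} The functions $\xi_l$ are affine along $Y$. Approximate their coefficients on $S'$ by compactly supported functions, and cut off far out along $Y$. This gives a compactly supported $\hat\xi$ with $\|\hat\xi-\xi\|_{\mathcal D}\le\eps_1$, for which the map
\[
y'\longmapsto\hat\xi(x-y')\,e^{(|x|^2-|x-y'|^2)/4},\qquad y'\in Y,\ |y'|\le2\sigma,
\]
is bounded in $C^1$, as a map into $\mathcal D$, independently of $\eps_1$ and $S$. Extend $\hat\xi$ to $\R^{n+1}$. For each term of our sequence, define
\[
G_X(y')=\kappa^{-1}\int_M\psi_X(x)\,\hat\xi(x-y')\,e^{-|x-y'|^2/4}\,d\mathcal H^n,\qquad y'\in Y,\ |y'|\le\sigma .
\]
This function is affine in $X$ and independent of $b$. Let $y_X$ be the projection of $x_0$ to $Y$. Step 1 applies to every subsequence. So, far enough along the sequence, every bad $b$ has an $X$ with
\begin{equation}\label{Slab}
|y_X|\le\sigma,\qquad\|G_X\|_{C^1}\le C,\qquad|G_X(y_X)-\Psi_{y_X}(b)|\le C\eps_1 .
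\end{equation}

\emph{Step 3: counting dimensions.} The pairs $(G_X,y_X)$ form an affine subspace of $C^1\times Y$ of dimension at most $n+2$. Those obeying the first two bounds in \eqref{Slab} are covered by $C\eps_1^{-(n+2)}$ balls of radius $\eps_1$. Fix all parameters except the $V_S$-component of $b_i$. For each ball, the last bound in \eqref{Slab} confines this component to a set of diameter $C\eps_1$ in $V_S\cong\R^{n+3}$. By Fubini's theorem, the choices satisfying \eqref{Slab} have probability at most $C\eps_1$. This is a contradiction.
\end{proof}

\subsection{Admissible flows}
Choose $\eps_*>0$ so that the local regularity theorem applies to Gaussian ratios below $1+\eps_*$, and so that non-flat shrinkers have entropy at least $1+2\eps_*$. Let
\[
\Theta(X,R)=R^{-2}\int_{t_0-2R^2}^{t_0-R^2}\Theta_X(t)\,dt .
\]
Fix a metric for weak convergence of the measures $d\mu_t\,dt$ on $\R^{n+1}\times[-2,-1]$. Let $3d_0>0$ be the distance between the flows of $\cS$ and those of the cylinders. Let $\mathfrak d(X,\rho)$ be the distance from the flow, viewed from $X$ at scale $\rho$, to the flows of $\cS$. Both $\Theta(X,R)$ and $\mathfrak d(X,\rho)$ depend continuously on the flow, the point and the scale.

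The constants are chosen in the following order.
\begin{itemize}
\item First $\sigma$ and $\tau_0$. They determine the constant $C_0$ in Lemma \ref{Adm} below.
\item Then $K$, with $2/K<\min\{\eps_*/2,\Lambda-\lambda[\Sigma]\}$, and $A_*=4(K+4)C_0$.
\item Then $\delta_1$ from Lemma \ref{Kick}, a large integer $N$, and small numbers $\delta$, $\eta$, $\kappa$, each depending on its predecessors.
\end{itemize}
Put $\gamma=C_0\kappa^2$ and $J=\lceil1/(K\gamma)\rceil$, so that $J\gamma\le2/K$.

A \emph{stage} is a triple $(\theta,R,\ell)$ with $0<2N\ell\le\eta^2R^2$. A point $X$ with $t_0\ge2R^2$ is \emph{eligible} for it if
\begin{equation}\label{Elig}
\Theta(X,R)\le\theta+\gamma,\qquad\mathfrak d(X,\eta R)\le d_0 .
\end{equation}
To each \emph{window} $[m\ell,(m+1)\ell]$, $m\in\mathbb N$, assign a scale $r$ and a starting time $s=m\ell-r^2$, where $r^2=\ell$ for odd $m$ and $r^2=N\ell$ for even $m$. The two scales will keep adjacent windows from interfering with each other.

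A \emph{candidate} for the window is an eligible point, with $t_0$ in the window, from which the flow at scale $\sqrt{t_0-s}$ is $\delta$-close on $[-2,-1]$ to an element of $\cS$. This depends only on the flow up to time $s$. At time $s$, choose as sites a maximal set of candidates whose spatial positions are $\sigma r$-separated. Add their pulses to the forcing, with parameters given by Lemma \ref{Kick}.

Given a list of at most $J$ stages with $\ell_{j+1}\le\ell_j/N^2$, carry this out at all starting times in chronological order, continuing the flow by Lemma \ref{Approx}. We call any resulting flow \emph{admissible}. By \eqref{Cost} below, admissible flows lie in a fixed bounded region of space-time, so each has finitely many pulses.

\begin{lem}\label{Adm}
An admissible flow with $q$ stages has the following properties.
\begin{enumerate}
\item For all $X$ and $t<t'<t_0$,
\begin{gather}
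\int_t^{t'}\!\!\int|W|^2\Phi_X\le\tfrac12D_X(t,t')+2q\gamma,\label{WCost}\\
\Theta_X(t')+\tfrac14D_X(t,t')\le\Theta_X(t)+q\gamma .\label{Cost}
\end{gather}
In particular, its entropy is at most $\Lambda$.
\item Viewed from a site at its scale, the flow is smooth, with $|A|\le C$, in $B_{2R_0}\times[-2,-1+2\tau_0]$. In particular, $W$ vanishes near the singular set.
\item Consider a sequence of admissible flows whose first $j$ stages are fixed and for which $\ell_{j+1}\to0$, if there is a further stage. A subsequence converges to a flow driven by the limiting pulses of the first $j$ stages alone. The limit satisfies \emph{(2)}, and satisfies \emph{(1)} with $q=j$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By continuity in time we may assume that the entropy is at most $2$. Call the sites of one stage and one parity of $m$ a \emph{generation}. In the coordinates of a site, let $Q_i=B_{R_0}\times[-2,-1]$ and $P_i=B_{R_0}\times[-1,-1+\tau_0]$.

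Suppose two sites of a generation of scale $r$ lie within $10R_0r$ of each other, and have different starting times less than $r^2/2$ apart. Then the flow is almost self-similar about two times that differ by at least $r^2/N$. For small $\delta$ this contradicts \eqref{Indep}. So within a generation the $Q_i$, and also the $P_i$, have overlap bounded independently of $N$. For different generations the $Q_i$ are disjoint. Indeed, each time slice of $Q_i$ contains a point with $|A|\ge c/r_i$, while $|A|\le C/r_i$ on its spatial double, and $N$ is large.

The scales of the generations decrease geometrically. So $|W|^2$ is at most the sum, over generations, of $C\kappa^2r^{-2}\mathbf 1_{\bigcup P_i}$. For one generation we estimate $r^{-2}\iint_{\bigcup P_i}\Phi_X$ by dividing the pulses, with starting times $s$, into three classes.

Pulses with $s\le t+2r^2$ or $t_0-s\le30r^2$ are active during a part of $(t,t')$ of length at most $Cr^2$. They contribute at most $C$.

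For the other pulses, write $X=(x_0,t_0)$ in the coordinates of the site, so that $t_0\ge10$. If $|x_0|>t_0$, then on $P_i$ the function $\Phi_X$ is at most $Ce^{-ct_0}$ times the Gaussian of twice the variance. Integrating in time, these pulses also contribute at most $C$ in total.

If $|x_0|\le t_0$, then the values of $\Phi_X$ on $Q_i\cup P_i$ are comparable. On the self-similar flow, $\psi_X/t_0=H+x_0\cdot\nu/(2t_0)$. So \eqref{HBelow} shows that the contribution of the pulse is at most $C$ times the part of $D_X(t,t')$ coming from $Q_i$.

Summing, $\iint|W|^2\Phi_X\le C\kappa^2(D_X(t,t')+q)$. This determines $C_0$ and gives \eqref{WCost} for small $\kappa$. Then \eqref{Cost} follows from \eqref{Mono}.

(2) Use the coordinates of the site. By compactness of $\cS$, there is a $\tau_1>0$ such that $\Theta_X(-1)\le1+\eps_*/2$ for all $X\in B_{4R_0}\times(-1,-1+\tau_1]$. We take $\tau_0\ll\tau_1$. By \eqref{Cost}, these ratios stay below $1+\eps_*$. Every site has a ratio above $1+\eps_*$ at its starting time, so no pulse of smaller scale occurs in this region. The forcing there is thus small in $C^\infty$, and local regularity gives (2). Moreover, for small $\tau_0$ the flow stays $C^1$-close to $S_i$ on $P_i$. By \eqref{AreaDown}, during the pulse
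\begin{equation}\label{Down}
\int\Div_{\mu_t}(Z_{S_i}+b_i)\,d\mu_t\le-1 .
\end{equation}

(3) In Brakke's inequality with a test function $\chi\ge0$, a pulse adds the term $\int(\chi\Div_{\mu_t}W_i+\nabla\chi\cdot W_i)\,d\mu_t$. By \eqref{Down} and $|\nabla\chi|^2\le C_\chi\chi$, this is at most
\[
\kappa\zeta r_i^{n-2}\big(-\chi(x_i)+Cr_i|\nabla\chi(x_i)|+C_\chi r_i^2\big)\le C_\chi\kappa\zeta r_i^n .
\]
Its time integral is at most $C_\chi r_i^{n+2}$. Taking $\chi=1$ shows that $\iint H^2\le\mathcal H^n(\Sigma)$. Each $Q_i$ contributes at least $cr_i^n$ to this integral, so $\sum r_i^n\le C$. The later stages therefore cause a total error of at most $C_\chi N\ell_{j+1}\to0$ in the integrated inequality. The proof of the compactness theorem \cite[Section 7]{Ilm} is unaffected by such errors, and the limit is cyclic by \cite{Wh2}.

Near a point of density one in the limit, \eqref{Cost} keeps the Gaussian ratios of the approximating flows below $1+\eps_*$. So no later stage has sites there, and the convergence is smooth. In particular the limit is unit-regular. Finally, (2) passes to the limit, and the proof of (1) applies to it.
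\end{proof}

\subsection{Induction on density}
We now choose the stages one at a time. Once $j$ stages are chosen, let $\fF_j$ be the set of all limits as in Lemma \ref{Adm}(3). This set is compact, and it contains the admissible flows with exactly these $j$ stages. As $\ell_{j+1}\to0$, flows in $\fF_{j+1}$ subconverge to flows in $\fF_j$.

The forcing of the first $j$ stages is bounded. So, if $R$ is small depending on those stages, their contribution to \eqref{WCost} over a time $2R^2$ is negligible. Then all flows in $\fF_j\cup\fF_{j+1}$ satisfy
\begin{equation}\label{Local}
\text{\eqref{WCost} and \eqref{Cost} with $q=2$, whenever }t\ge t_0-2R^2 .
\end{equation}

\begin{lem}\label{Plateau}
Suppose \eqref{Local} holds, and $X$ is a singular point with $\Theta(X,R)\le\Theta(X)+(K+2)\gamma$. Then the flow viewed from $X$ at scale $\rho$ is $\delta/2$-close on $[-4,-\delta]$ either to an element of $\cS$ for every $\rho\le\eta R$, or to a cylinder for every $\rho\le\eta R$.
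\end{lem}
\begin{proof}
By \eqref{Local}, both $D_X(t_0-R^2,t_0)$ and the corresponding integral of $|W|^2\Phi_X$ are at most $CK\gamma$. If $\eta,\kappa\to0$, then the flows viewed at scales $\rho\le\eta R$ therefore subconverge to the flow of a non-flat shrinker of entropy at most $\Lambda$. This shrinker is smooth. As in the proof of Lemma \ref{Adm}(3), no pulses of vanishing scale occur near it, so the convergence is smooth. Hence, for small $\eta$ and $\kappa$, one of the alternatives holds at each scale. The continuous function $\mathfrak d(X,\cdot)$ is less than $d_0$ in the first case and greater than $2d_0$ in the second, so the same one holds at all scales.
\end{proof}

\begin{prop}\label{Generic}
Some admissible flow has only cylindrical singularities.
\end{prop}
\begin{proof}
Consider the pairs $(\cM,X)$, where $\cM\in\fF_j$ and $X$ is a non-cylindrical singularity. By Lemma \ref{Adm}(2) and Theorem \ref{BLThm}(2), they form a compact set. If it is empty, we are done. Otherwise let $\theta=\theta_j\in[1+2\eps_*,2)$ be the largest density on it. It suffices to choose a further stage for which all non-cylindrical singularities in $\fF_{j+1}$ have density less than $\theta-K\gamma$, for then the process stops after at most $J$ stages.

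By compactness and \eqref{Mono}, for small $R$ we have $\Theta(X,R)<\theta+\gamma$ on this set. Fix such an $R$ for which \eqref{Local} also holds. Suppose that the stage $(\theta,R,\ell)$ fails for a sequence $\ell\to0$. We obtain flows $\cM_i\in\fF_{j+1}$ with non-cylindrical singularities $X_i$ of density at least $\theta-K\gamma$. Let $(\cM_i,X_i)\to(\cM,X)$, with $\cM\in\fF_j$. By \eqref{Cost}, $\Theta(X)\ge\theta-(K+1)\gamma$. In particular, $X$ is singular.

We claim that $X$ is not cylindrical. If it were, then by Lemma \ref{Plateau} it would not be eligible. Eligibility is a closed condition, so for large $i$ the new stage would have no sites near $X$. The earlier stages have no pulses there either. Theorem \ref{BLThm}(2) would then make $X_i$ cylindrical, which proves the claim.

Consequently $\Theta(X,R)<\theta+\gamma$, and Lemma \ref{Plateau} gives $\mathfrak d(X,\eta R)<d_0$. So \eqref{Elig} holds strictly at $X_i$ for large $i$. By Lemma \ref{Plateau} again, $\cM_i$ viewed from $X_i$ is $\delta/2$-close to an element of $\cS$ at every scale $\rho\le\eta R$. Take a window containing the time of $X_i$, with starting time $s$. In all admissible flows sufficiently near $\cM_i$, the point $X_i$ is a candidate for this window. It therefore lies within $\sigma r$ of a site.

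Next, only pulses of this window meet the region that appears in the definition of a quiet point. Pulses of a larger generation are excluded by Lemma \ref{Adm}(2), because $X_i$ is singular and $N$ is large. Pulses of a smaller generation are excluded because the curvature in the region is at most $C(\delta_1)/r$. Other windows of the same generation are excluded by \eqref{Indep}, as in the proof of Lemma \ref{Adm}(1).

By Lemma \ref{Kick}, $X_i$ is not quiet, so the region contributes more than $A_*\kappa^2$ to $D_{X_i}$. The convergence to $\cM_i$ is smooth there, so the same lower bound holds, non-strictly, in $\cM_i$. Now \eqref{Local} gives
\[
\Theta(X_i)\le\Theta(X_i,R)+2\gamma-\tfrac14A_*\kappa^2\le\theta+3\gamma-(K+4)\gamma<\theta-K\gamma,
\]
a contradiction.
\end{proof}

\begin{thm}\label{LargeK}
If $2k+3>n$, then $\Sigma$ is $(k+1)$-compressible.
\end{thm}
\begin{proof}
Let $\cM$ be given by Proposition \ref{Generic}, and let $\eps_i,c_i$ be as in the definition of an approximable flow. By Lemma \ref{Good}, it suffices to show that, for large $i$, all critical points on $\{u^{\eps_i}=c_i\}$ are good.

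If not, take a sequence of critical points that are not good. The translated graphs have normal $\e$ at these points, and converge smoothly to $\cM\times\R$ on its regular part. So the points subconverge to a singularity of $\cM\times\R$. This singularity is cylindrical, and $W$ vanishes near it. By Theorem \ref{BLThm}(2), $H\ne0$ at the points, and the graphs viewed at scale $|H|^{-1}$ subconverge to an asymptotically cylindrical flow. The limit has entropy at most $\Lambda$, and $\nu\cdot\e\ge0$. Since $\partial_tu=\Delta u$ at a critical point, Lemma \ref{Rank} shows that the points are good after all.
\end{proof}

\section{Entropy of a Surgery and Proofs of the Theorems}\label{Surg}

For the converse we need a neck that joins a hyperplane to a cylinder with almost no extra entropy.

\begin{lem}\label{Trumpet}
For $j\ge1$ and $\eps>0$, there is a rotationally symmetric hypersurface $\Gamma\subset\R^{j+1}\times\R$ with $\lambda[\Gamma]\le\lambda_j+\eps$ whose profile curve turns monotonically from a ray in $\{|x|=1\}$ into a ray in $\{y=0\}$.
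\end{lem}
\begin{proof}
Given $x_0\in\R^{j+1}$, put $r_0=(2j+|x_0|^2)^{1/2}$ and $p(\vartheta)=r_0-x_0\cdot\vartheta$ for $\vartheta\in\Sp^j$. The function $(\sqrt{2j}/p)^j$ is the Jacobian of a conformal map of $\Sp^j$, and $r^je^{-rp/2}\le(2j/(ep))^j$. Hence
\[
F[\Sp^j(r)-x_0]=(4\pi)^{-\frac j2}e^{\frac j2-\frac{(r-r_0)^2}4}\int_{\Sp^j}r^je^{-rp/2}\,d\vartheta\le\lambda_je^{-\frac{(r-r_0)^2}4}.
\]
Integrate this along a profile curve. Every Gaussian integral of a piece of a hypersurface of revolution is then at most $\lambda_j$ times a Gaussian integral, of the same scale, of the corresponding plane curve.

Parametrize the profile by arclength $s$. Let it descend along $\{r=1\}$ for $s\le0$. For $s\ge0$, let it turn outward through a right angle with curvature at most $\delta/(1+s)$. As $\delta\to0$, all rescaled limits of the part $\{s\ge0\}$ are lines or rays. So this part of $\Gamma$ has Gaussian integrals at most $\lambda_j+o(1)$. The same holds for the whole of $\Gamma$ at scales below any fixed $\rho_0$. At larger scales, the half-cylinder $\{s\le0\}$ contributes at most $C\rho_0^{-j}$. Choose $\rho_0$ large and then $\delta$ small.
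\end{proof}

\begin{prop}\label{Tube}
Let $\Sigma$ be a closed hypersurface, possibly empty, and let $j\ge1$ and $\eps>0$. The compression of $\Sigma$ along an $(n-j)$-disc $D$ is isotopic to a hypersurface of entropy at most $\max\{\lambda[\Sigma],\lambda_j\}+2\eps$.
\end{prop}
\begin{proof}
We may assume that $D$ meets $\Sigma$ orthogonally. Extend $D$ slightly past its boundary, and let $y$ be the signed distance to $\partial D$ in the extension. Choose tubular coordinates $x\in\R^{j+1}$ that are orthonormal along $D$ and in which $\Sigma$ is $\{y=0\}$. Near $\partial D$, replace $\Sigma$ by the hypersurface given in the variables $(x,y)$ by $\rho\Gamma$, and continue it by the tube $\{|x|=\rho\}$ over the rest of $D$. If $j=n$, simply add a sphere of radius $\rho$. This is the compression along $D$.

In any ball of radius $r\ge\rho$, the new part has area at most $C\rho^jr^{n-j}$. Let $\rho\to0$, and consider Gaussian integrals at scales $r=r(\rho)$. If $r/\rho\to\infty$, then the new part contributes $o(1)$. If $r/\rho$ is bounded, then the rescaled hypersurfaces subconverge, with bounded area ratios, to a rescaling of $\Gamma\times\R^{n-j-1}$ or of $\Sp^j\times\R^{n-j}$, to a hyperplane, or to the empty set. The bound follows.
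\end{proof}

\begin{lem}\label{One}
For $n\ge3$, every closed connected hypersurface $\Sigma\subset\R^{n+1}$ is $1$-compressible.
\end{lem}
\begin{proof}
The region $\Omega$ bounded by $\Sigma$ has a handle decomposition relative to $\Sigma$ with no $0$-handles, and with the $1$-handles attached first. Compressing along the cores reduces $\Sigma$ to the empty set, and compression along an arc preserves connectedness. So it suffices to realize the compression $\Sigma_\alpha$ along an arc $\alpha\subset\Omega$ by discs of dimension at least two.

Join the ends of $\alpha$ by an arc in $\Sigma$. Since $n+1\ge4$, the resulting circle bounds an embedded $2$-disc $E$ which lies in $\Omega$ near its boundary and whose interior is transverse to $\Sigma$. Compress successively along innermost subdiscs of $E$. We obtain a hypersurface $\Sigma'$ that misses the interior of $E$. The compression of $\Sigma'_\alpha$ along $E$ cancels the one along $\alpha$. Thus $\Sigma'_\alpha$ arises from $\Sigma'$ by an isotopy and a compression along an $(n-1)$-disc. Finally, undo the earlier compressions, again by $(n-1)$-discs. The result is $\Sigma_\alpha$.
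\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
A round sphere is $n$-compressible. If $\Sigma$ is any other closed self-shrinker, up to translation and dilation, then a small perturbation lowers its entropy \cite[Theorem 0.12]{CM}. In all remaining cases, a short mean curvature flow lowers the entropy strictly. So, after an isotopy, $\lambda[\Sigma]<\lambda_k$. Now apply Theorem \ref{SmallK} or Theorem \ref{LargeK}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Inf}]
By Lemma \ref{One}, $d=d(\Sigma)\ge1$. If $d=n$, then $\Sigma$ bounds a smooth ball, so it is isotopic to the round sphere, which has least entropy by \cite{BW1,Zhu}.

Let $d\le n-1$. By Theorem \ref{Main}, every hypersurface isotopic to $\Sigma$ has entropy greater than $\lambda_d$. On the other hand, reversing the compressions builds $\Sigma$ from the empty set by isotopies and compressions along $(n-j)$-discs with $j\ge d$. Applying Proposition \ref{Tube} at each step gives hypersurfaces isotopic to $\Sigma$ with entropy arbitrarily close to $\lambda_d$.
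\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
The trace of the compressions is a compact connected hypersurface of $\R^{n+2}$ with boundary $\Sigma$, so it is parallelizable. Read backward, it is built from handles of index at most $n-k-1$. Thus $\Sigma$ is obtained from spheres by surgeries of codimension at least $k+2\ge3$, and it admits positive scalar curvature by \cite{GL}. If $k=n-1$, then $\Sigma$ bounds a smooth ball, so it is isotopic to the round sphere.
\end{proof}

\end{document}
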